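\documentclass[reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{prop}{\bf Proposition}[section]
\newtheorem{thm}[prop]{\bf Theorem}
\newtheorem{lem}[prop]{\bf Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{\bf Definition}
\newtheorem{rmk}[prop]{\bf Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Qbar{\overline{\mathbb{Q}}}
\def\sC{{}^*\mathbb{C}}
\def\DV{\Delta V}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On coincidences between volumes of hyperbolic Dehn fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hodgson and Masai found an infinite sequence of Dehn fillings on the figure eight knot complement that are determined by their volumes amongst all orientable hyperbolic 3-manifolds. We show that the $(a,b)$ filling is determined by its volume when $4\nmid a$, and shares its volume with exactly one other manifold when $4\mid a$, with only $o(\log\log T)$ exceptions in the range $|a|,|b|\le T$. All but finitely many volumes below that of the figure eight knot complement are attained by at most three manifolds. We prove a similar uniqueness result for cusped fillings on the $(-2,3,8)$-pretzel link complement. For an arbitrary cusp, we show that at most 12 long slopes give fillings of the same volume. The proofs combine Runge's method with an argument of Ax.
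\end{abstract}

\maketitle

\section{Introduction}

In this paper hyperbolic 3-manifolds are complete, orientable and of finite volume, and are counted up to homeomorphism. By the work of J{\o}rgensen and Thurston (see \cite{Th}, \cite{Gr}), only finitely many of them have any given volume $v$. We write $N(v)$ for their number, and $N_C(v)$ for the number that are cusped. A manifold of volume $v$ is \emph{determined by its volume} if $N(v)=1$.

The first example was the Weeks manifold, which Gabai, Meyerhoff and Milley \cite{GMM}, \cite{Mi} proved to be the unique manifold of least volume. The least limit point of the set of volumes is $v_\omega=2.029883\ldots$. Cao and Meyerhoff \cite{CM} proved that the cusped manifolds of this volume are the figure eight knot complement $m004$ and its sister $m003$.

Hodgson and Masai \cite[Theorem 3.1]{HM} proved that infinitely many Dehn fillings $m004(a,b)$ are determined by their volumes. In their examples $a^2+12b^2$ is a prime lying in a long gap between the values of $X^2+XY+Y^2$. They obtained a similar result for $N_C$ by filling one cusp of the $(-2,3,8)$-pretzel link complement $m125$ \cite[Theorem 4.1]{HM}. Some condition on $(a,b)$ is needed, since Hodgson, Meyerhoff and Weeks \cite{HMW} had shown that $m004(a,b)$ has the same volume as a filling of $m003$ when $4\mid a$. Question 4 in \cite[\S9]{HM} asks whether there are any further coincidences amongst the fillings of these two manifolds.

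For a 1-cusped manifold with quadratic cusp shape, Jeon \cite{J2} proved that the number of fillings of any given volume is bounded by a constant depending on the manifold. For other cusp shapes, Jeon and Oh \cite{JO} proved that $O((|p|+|q|)^\epsilon)$ fillings have the same volume as the $(p,q)$ filling. These papers conjecture that equalities between volumes of long fillings are all explained by a finite group of rational matrices. In the form given in \cite{JO}, this would imply that at most 6, 4 or 2 long slopes give the same volume, according as the cusp shape lies in $\Q(\sqrt{-3})$, in $\Q(i)$, or in neither.

\medskip
Our main result (Theorem \ref{fig8}) is that
\[
N\bigl(\vol (m004(a,b))\bigr)=
\begin{cases}1&\text{if }4\nmid a,\\ 2&\text{if }4\mid a,\end{cases}
\]
for all but $o(\log\log T)$ of the relatively prime pairs with $|a|,|b|\le T$. More precisely, for any fixed $\lambda>1$ and all large $T$, the fillings with $T\le a^2+12b^2\le T^\lambda$ produce at most one volume at which this formula fails. We also control the exceptional volumes: $N(v)\le3$ for all but finitely many $v<v_\omega$.

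Our second result (Theorem \ref{pretzel}) is that, again with $o(\log\log T)$ exceptions, every filling on one cusp of $m125$ is determined by its volume amongst cusped manifolds.

Both follow from a statement about arbitrary cusps (Theorem \ref{general}). It shows that the conjectured description of equal volumes holds for all but $o(\log\log T)$ slopes. It also shows that twice the bounds predicted by Jeon and Oh, namely 12, 8 and 4, hold for all sufficiently long slopes.

We do not prove that the number of exceptions is finite, and our results are not effective. The obstacle to finiteness is described in section \ref{open}.

\medskip
The proofs adapt two classical arguments. The first is Runge's method \cite{Ru}, in which one constructs an integer polynomial that is small, and hence zero, at the integer points under study. The second is Ax's proof of the functional Schanuel conjecture \cite{Ax}, which we extend to include the volume function. We also use a finiteness theorem of Bombieri, Masser and Zannier \cite{BMZ}. The idea of applying such theorems on unlikely intersections to Dehn filling is due to Jeon \cite{J1}.

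\medskip
The paper is organised as follows. Section \ref{setup} recalls the Neumann--Zagier volume formula, states the key result (Theorem \ref{key}), and deduces Theorem \ref{general} from it. Section \ref{count} proves an inequality for sequences of Dehn fillings, which is used in section \ref{pairs} to prove the key result. Sections \ref{sec.fig8} and \ref{sec.pretzel} contain the applications to $m004$ and $m125$, and section \ref{open} lists some remaining questions.

\section{Dehn fillings with the same decrease in volume}\label{setup}

By a \emph{cusp} $C$ we mean a cusp of a hyperbolic 3-manifold $M$, together with a basis for the first homology of its cross section. A \emph{slope} on $C$ is a primitive vector $x=(p,q)\in\Z^2$, up to sign. We write $M(x)$ for the filling along $x$, leaving any other cusps complete.

Let $u,v$ be the logarithms of the holonomies of the basis curves, for the hyperbolic structures near the complete one that remain complete at the other cusps. We use the following facts from \cite{NZ}; see also \cite[\S2]{JO}.

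\begin{enumerate}
\item[(i)] We have $v=f(u)$, where $f$ is an odd holomorphic function near $0$ and the cusp shape $\tau=f'(0)$ is not real. Reversing the orientation of $M$ conjugates the coefficients of $f$, so we may assume that $\im\tau>0$.
\item[(ii)] The points $(e^u,e^{f(u)})$ lie on an irreducible algebraic curve defined over $\Qbar$.
\item[(iii)] Let $\Gamma$ be the germ at $0$ of the graph of $f$. For each large $x=(p,q)\in\R^2$ there is a unique small $w=(u,v)\in\Gamma$, the \emph{filling point}, with
\begin{equation}\label{fill}
x\cdot w=pu+qv=2\pi i .
\end{equation}
Put
\begin{equation}\label{volume}
\DV(x)=\tfrac14\im\bigl(\bar uv+\Psi(u)\bigr),\qquad \Psi(u)=\int_0^u(u\,dv-v\,du),
\end{equation}
where the integral is taken along $\Gamma$. If $x$ is a sufficiently long slope, then $M(x)$ is hyperbolic and $\DV(x)=\vol(M)-\vol(M(x))$.
\end{enumerate}

By (ii), the Taylor coefficients of $f$ lie in a number field, since this is true of any power series that is algebraic over $\Qbar(X)$. Also $f$ is not linear, because $e^u$ and $e^{\tau u}$ are algebraically independent functions. At a filling point $u$ and $v$ are linearly independent over $\R$, and $|u|\asymp|x|^{-1}$. Expanding (\ref{volume}) gives the Neumann--Zagier asymptotic formula
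\begin{equation}\label{asymp}
\DV(x)=\frac{\pi^2}{|\zeta|^2}-\pi^4\re\frac{\kappa}{\zeta^4}+O(|x|^{-6}),\qquad \zeta=\zeta(x)=\frac{p+q\tau}{\sqrt{\im\tau}},
\end{equation}
where $\kappa\in\C$ depends only on the cusp. Whenever we write $\DV(x)$, we assume that $x$ is long enough for (iii) to apply, and we use the function belonging to the cusp on which $x$ lies.

\medskip
The expected source of equal volumes is the following set of matrices, studied in \cite{JO}. Primes denote data belonging to a second cusp $C'$.

\begin{defi}
Let $G(C,C')$ be the set of $\sigma\in GL(2,\Q)$ such that $\sigma\Gamma=\Gamma'$ or $\sigma\overline\Gamma=\Gamma'$. A slope $x$ on $C$ and a slope $x'$ on $C'$ are \emph{related} if $x=\sigma^Tx'$ for some $\sigma\in G(C,C')$. They form a \emph{sporadic pair} if $\DV(x)=\DV'(x')$ and they are not related.
\end{defi}

Since $G(C,C)$ contains $\pm I$, and these sets are compatible with products and inverses, being related is an equivalence relation on slopes. Part (a) of the next lemma is also in \cite{JO}.

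\begin{lem}\label{group}
\begin{enumerate}
\item[(a)] The group $G(C,C)$ has order at most $12$ if $\tau\in\Q(\sqrt{-3})$, at most $8$ if $\tau\in\Q(i)$, and at most $4$ otherwise. In particular, its elements have determinant $\pm1$.
\item[(b)] If $\sigma\in G(C,C')$, then $\gamma=\sigma^T$ satisfies
\begin{equation}\label{scale}
\DV'(y)=|\det\gamma|\,\DV(\gamma y)\quad\text{for all large }y\in\R^2.
\end{equation}
\item[(c)] If $\gamma\in GL(2,\Q)$ satisfies (\ref{scale}), then there is $\mu\in\C$ with $|\mu|^2=|\det\gamma|$ such that either
\[
\zeta\circ\gamma=\mu\zeta'\text{ and }\kappa'=|\mu|^2\mu^{-4}\kappa,
\quad\text{or}\quad
\zeta\circ\gamma=\mu\overline{\zeta'}\text{ and }\overline{\kappa'}=|\mu|^2\mu^{-4}\kappa .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The matrices preserving $\Gamma$ form a subgroup of index at most 2. Use coordinates $(s_1,s_2)$ with respect to the basis $(1,\tau),(1,\bar\tau)$ of $\C^2$. Then $\Gamma$ has an equation $s_2=cs_1^n+\cdots$ with $c\ne0$ and $n\ge3$. A rational matrix $\sigma$ preserving $\Gamma$ acts as $\mathrm{diag}(\mu,\bar\mu)$, where $\mu=\sigma_{11}+\sigma_{12}\tau$ and $\mu^n=\bar\mu$. So $\mu$ is a root of unity of degree at most 2, and $\tau\in\Q(\mu)$ unless $\mu=\pm1$. The bounds follow.

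(b) If $w$ is the filling point of $\sigma^Ty$, then the filling point of $y$ is $\sigma w$ or $-\sigma\bar w$. The expression (\ref{volume}) is multiplied by $\det\sigma$ in the first case and by $-\det\sigma$ in the second. This factor is positive by (\ref{asymp}).

(c) The terms of degree $-2$ in (\ref{scale}) show that $\zeta'(y)\mapsto\zeta(\gamma y)$ is a similarity of $\C$ with ratio $|\det\gamma|^{1/2}$. Now compare the terms of degree $-4$.
\end{proof}

Our key result says that there is essentially at most one sporadic pair in any polynomial range of lengths.

\begin{thm}\label{key}
Let $\mathcal C$ be a finite set of cusps and let $\lambda>1$. There is a constant $T_0$ with the following property. Let $(x_1,x_2)$ and $(x_3,x_4)$ be sporadic pairs of slopes on cusps in $\mathcal C$, with $T_0\le|x_j|\le|x_l|^\lambda$ for all $j,l$. Then each of $x_3,x_4$ is related to one of $x_1,x_2$.
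\end{thm}

\noindent{\bf Key Idea.} If $2\pi i$ is replaced by a variable, then all our equations are given by power series with algebraic coefficients. Runge's method shows that integer solutions cannot be Zariski dense in a variety whose dimension exceeds that of the analytic solution set. The new variable raises the dimension of the solution set by one, and each sporadic equality lowers it by one. So there is room for one such equality but not for two.

\medskip
The proof occupies sections \ref{count} and \ref{pairs}. We first record the consequences. Call a set of positive numbers \emph{thin} if it is finite, or is a sequence $\Delta_1>\Delta_2>\cdots$ with
\[
\Delta_n\to0\quad\text{and}\quad \frac{\log\Delta_{n+1}}{\log\Delta_n}\to\infty .
\]

\begin{thm}\label{general}
Let $\mathcal C$ be a finite set of cusps.
\begin{enumerate}
\item[(a)] For all sufficiently small $\Delta>0$, the slopes $x$ on cusps in $\mathcal C$ with $\DV(x)=\Delta$ lie in at most two classes of related slopes. Hence a cusp of shape $\tau$ carries at most $12$ such slopes if $\tau\in\Q(\sqrt{-3})$, at most $8$ if $\tau\in\Q(i)$, and at most $4$ otherwise.
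\item[(b)] Assume that $|\det\sigma|=1$ for all $\sigma\in G(C,C')$ with $C,C'\in\mathcal C$; this always holds if $\mathcal C$ has one element. Then the values of $\DV$ at sporadic pairs form a thin set. The number of slopes $x$ with $|x|\le T$ and $\DV(x)$ in this set is $o(\log\log T)$.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Suppose that $x_1,x_2,x_4$ are pairwise unrelated and have the same small value of $\DV$. Their lengths are comparable by (\ref{asymp}), so this contradicts Theorem \ref{key} with $x_3=x_1$ and $\lambda=2$. A class contains at most $|G(C,C)|/2$ slopes on $C$, so the bounds follow from Lemma \ref{group}(a).

(b) Suppose that there are infinitely many such values. Since $\DV(x)\asymp|x|^{-2}$, they form a decreasing sequence $\Delta_n\to0$. Suppose that $\log\Delta_{n+1}/\log\Delta_n$ is bounded on an infinite set of $n$. For large $n$ in this set, Theorem \ref{key} shows that a slope with value $\Delta_{n+1}$ is related to a slope with value $\Delta_n$. Then $\Delta_{n+1}=\Delta_n$ by Lemma \ref{group}(b), a contradiction. So the set is thin, which implies that $n=o(\log\log(1/\Delta_n))$. The count now follows from (a).
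\end{proof}

\begin{rmk}
If $G(C,C)=\{\pm I\}$, then all but $o(\log\log T)$ of the slopes with $|x|\le T$ are determined by their volumes amongst the slopes on $C$. There is no restriction on the degree of $\tau$. This gives a partial answer to Question 5 of \cite[\S9]{HM}.
\end{rmk}

\section{A dimension count for sequences of Dehn fillings}\label{count}

To avoid passing repeatedly to subsequences, fix a non-principal ultrafilter on the positive integers. A property holds for \emph{almost all} $n$ if it holds on a set in the ultrafilter. Identifying complex sequences that agree for almost all $n$ gives a field $\sC$, containing $\C$ as the constant sequences. Conjugation and the exponential function act on $\sC$ term by term. Every element of $\sC\setminus\C$ is transcendental over $\C$. In particular, this applies to a convergent sequence whose terms differ from its limit.

A \emph{long tuple} $(x_1,\dots,x_k)$ consists of sequences $x_j=(x_j^{(n)})$ of primitive vectors on fixed cusps $C_j$, such that $|x_j^{(n)}|\to\infty$ and $|x_j^{(n)}|\le|x_l^{(n)}|^\lambda$ for some constant $\lambda$ and all $j,l,n$. We regard $x_j=(p_j,q_j)$ and its filling point $w_j=(u_j,v_j)$ as vectors over $\sC$. To treat these points and their conjugates together, put
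\[
w_{k+j}=\bar w_j,\qquad x_{k+j}=-x_j,\qquad \Gamma_{k+j}=\overline{\Gamma_j},
\]
and obtain $f_{k+j},\Psi_{k+j}$ by conjugating the coefficients of $f_j,\Psi_j$. Then $v_\nu=f_\nu(u_\nu)$ and $x_\nu\cdot w_\nu=2\pi i$ for $1\le\nu\le2k$.

Let $U\subset\sC$ be the $\Q$-span of all the $u_\nu$ and $v_\nu$. Let $L\subset\sC$ be the field generated over $\Qbar$ by the elements $e^y$ with $y\in U$. Define
\[
\ell_\nu=p_\nu\otimes u_\nu+q_\nu\otimes v_\nu\in\sC\otimes_\Q U,\qquad
S_j=u_j\wedge v_j-\bar u_j\wedge\bar v_j\in\textstyle\bigwedge^2_\Q U .
\]
We attach three integers to the tuple:
\begin{itemize}
\item $\beta$ is the transcendence degree of $L$ over $\Q$;
\item $m$ is the dimension of the $\sC$-span of $\ell_1,\dots,\ell_{2k}$;
\item $r$ is the dimension of the space of elements $\sum c_jS_j$, where $c\in\Q^k$ ranges over the solutions of $\sum c_j\DV(x_j)=0$ in $\sC$.
\end{itemize}

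The purpose of this section is to prove the following.

\begin{prop}\label{ineq}
Every long tuple satisfies $\beta\le m$ and $m+r\le\beta+1$. In particular, $r\le1$.
\end{prop}

\subsection{Derivations}
Put $g_\nu=f_\nu'(u_\nu)$. This sequence converges to a non-real number. Since $f_\nu'$ is not constant, its terms eventually differ from the limit. So $g_\nu$ is transcendental, and so is $e^{u_\nu}$. Let $P(X,Y)=0$ be the irreducible equation over $\Qbar$ satisfied by $(e^u,e^{f_\nu(u)})$. As $e^{u_\nu}$ is transcendental, $P_Y$ is non-zero at $(e^{u_\nu},e^{v_\nu})$, and $g_\nu$ is the value of $-XP_X/(YP_Y)$ there. Thus $g_\nu$ is algebraic over $\Q(e^{u_\nu})$.

Each derivation $\partial:L\to\sC$ defines a $\Q$-linear map $\partial^\flat:U\to\sC$ by $\partial^\flat y=\partial(e^y)/e^y$. Applying $\partial$ to the equation $P=0$ gives
\begin{equation}\label{tangent}
\partial^\flat v_\nu=g_\nu\,\partial^\flat u_\nu .
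\end{equation}

\begin{lem}\label{easy}
We have $\beta\le m$.
\end{lem}

\begin{proof}
The derivations $L\to\sC$ form a $\sC$-vector space of dimension $\beta$. Extend each $\partial^\flat$ to a linear form on $\sC\otimes U$. Then $\partial^\flat\ell_\nu=(p_\nu+q_\nu g_\nu)\partial^\flat u_\nu$, and $p_\nu+q_\nu g_\nu\ne0$ because $g_\nu$ is not real. So if $\partial^\flat$ vanishes on the span of the $\ell_\nu$, then $\partial=0$.
\end{proof}

\subsection{Runge's method}
Let $K\subset\C$ be a number field containing the coefficients of all the $f_\nu$. Let $\mathcal O$ be the ring of convergent complex power series in $t_0,\dots,t_{2k}$, and let $R\subset\mathcal O$ consist of the series with coefficients in $K$. Then $R$ is a Noetherian local ring \cite[\S45]{Na}. (The usual proof for $\mathcal O$ applies, since Weierstrass division does not enlarge the field of coefficients.) Denote its maximal ideal by $\mathfrak m$.

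The points
\[
t^{(n)}=\bigl(2\pi i\,u_1^{(n)},\,u_1^{(n)},\dots,u_{2k}^{(n)}\bigr)\in\C^{2k+1}
\]
tend to $0$, so evaluation at these points defines a homomorphism $R\to\sC$. Let $\mathfrak p$ be its kernel, and let $\delta$ be the Krull dimension of $R/\mathfrak p$. We identify the fraction field $F_0$ of $R/\mathfrak p$ with a subfield of $\sC$.

The field $F_0$ contains $U$, the elements $e^y$ for $y\in U$, and the elements $\Psi_\nu(u_\nu)$. It contains $z=t_0/t_1$, whose value in $\sC$ is $2\pi i$. Solving (\ref{fill}) and its conjugate gives
\begin{equation}\label{solve}
(p_j,q_j)=\frac{z}{u_j\bar v_j-\bar u_jv_j}\,\bigl(v_j+\bar v_j,\,-u_j-\bar u_j\bigr),
\end{equation}
so $F_0$ also contains the $p_j$ and $q_j$.

\begin{lem}\label{runge}
The field $\Q(p_1,q_1,\dots,p_k,q_k)$ has transcendence degree at most $\delta$ over $\Q$.
\end{lem}

\begin{proof}
Put
\[
H=t_1\prod_{j=1}^k\bigl(t_jf_{k+j}(t_{k+j})-t_{k+j}f_j(t_j)\bigr)\in R.
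\]
We have $|u_j\bar v_j-\bar u_jv_j|\asymp|u_j|^2\asymp|x_j|^{-2}$. Since the lengths of the slopes are polynomially comparable, there is a positive integer $B$ with $|H(t^{(n)})|\ge|t^{(n)}|^B$ for all large $n$.

Let $\xi=(\xi_0,\dots,\xi_\delta)$ consist of any $\delta+1$ of the $p_j$ and $q_j$. By (\ref{solve}), $\xi$ is the value of $\phi/H$ for some $\phi\in R^{\delta+1}$. Consider the $\Q$-linear map
\[
P\longmapsto H^DP(\phi/H)\in R/(\mathfrak p+\mathfrak m^{BD+1})
\]
on rational polynomials of degree at most $D$ in $\delta+1$ variables. Its source has dimension at least $D^{\delta+1}/(\delta+1)!$. By the Hilbert--Samuel theorem, its target has dimension $O(D^\delta)$ over $\Q$. So for some $D$ the kernel contains a non-zero polynomial $P$ with integer coefficients.

Fix this $P$. For almost all $n$,
\[
|H(t^{(n)})|^D\,|P(\xi^{(n)})|=O\bigl(|t^{(n)}|^{BD+1}\bigr),
\]
and hence $|P(\xi^{(n)})|=O(|t^{(n)}|)$. But $P(\xi^{(n)})$ is an integer, so it is zero for almost all $n$. Thus $P(\xi)=0$.
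\end{proof}

\subsection{Ax's argument}
For any proper ideal $I\subset R$, the rings $R/I$ and $\mathcal O/I\mathcal O$ have the same Hilbert--Samuel function, hence the same dimension. So we can choose a prime ideal $\mathfrak q\supset\mathfrak p\mathcal O$ with $\dim\mathcal O/\mathfrak q=\delta$. Then $\mathfrak q\cap R=\mathfrak p$, because $\dim R/I<\delta$ for every ideal $I$ strictly containing $\mathfrak p$.

Therefore $F_0$ embeds in the fraction field $F$ of $\mathcal O/\mathfrak q$. This is the field of meromorphic functions on an irreducible analytic germ of dimension $\delta$. For the rest of this section we work in $F$. There $z$ is a function on the germ, and the filling equations read $x_\nu\cdot w_\nu=z$.

A generic linear projection presents the germ as a finite branched cover of $\C^\delta$. The coordinate vector fields lift to derivations $D_1,\dots,D_\delta$ of $F$. These obey the chain rule for convergent series, their common kernel is $\C$, and the matrix $(D_at_\nu)$, $0\le\nu\le 2k$, has rank $\delta$.

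Let $\Omega$ be the space of K\"ahler differentials of $F$ over $\C$. We use the following lemma from \cite{Ax}; see also \cite[Proposition 4]{Ro}.

\begin{lem}\label{axlemma}
Let $a_1,\dots,a_s\in\C$ be linearly independent over $\Q$, let $h_1,\dots,h_s\in F^\times$ and let $h\in F$. If $\sum a_l\,dh_l/h_l=dh$ in $\Omega$, then every $h_l$ lies in $\C$.
\end{lem}

Let $E\subset F$ be generated over $\C$ by $z$ and all the $p_\nu,q_\nu,u_\nu,v_\nu,e^{u_\nu},e^{v_\nu}$. Let $\Omega_E\subset\Omega$ be the $F$-span of the differentials of elements of $E$. Choose a basis $y_1,\dots,y_\rho$ of $U$.

\begin{lem}\label{ax}
We have $\dim_F\Omega_E\ge\delta+\rho+r$.
\end{lem}

\begin{proof}
Let $\Omega_0\subset\Omega$ be the subspace annihilated by $D_1,\dots,D_\delta$. Since $t_0,\dots,t_{2k}\in E$, the space $\Omega_E\cap\Omega_0$ has codimension $\delta$ in $\Omega_E$. We will find $\rho+r$ independent elements in it.

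For $y\in U$ put
\[
\theta(y)=\frac{d(e^y)}{e^y}-dy .
\]
This form is closed, depends $\Q$-linearly on $y$, and lies in $\Omega_E\cap\Omega_0$. We also write $\theta$ for the induced map $\C\otimes\bigwedge^2U\to\bigwedge^2\Omega$. Next put
\[
\psi_\nu=2\bigl(u_\nu\theta(v_\nu)-v_\nu\theta(u_\nu)\bigr)+u_\nu\,dv_\nu-v_\nu\,du_\nu-d\bigl(\Psi_\nu(u_\nu)\bigr).
\]
This lies in $\Omega_0$ by the definition of $\Psi_\nu$. As $e^{u_\nu}$ and $e^{v_\nu}$ are algebraically dependent, $(du_\nu+\theta(u_\nu))\wedge(dv_\nu+\theta(v_\nu))=0$. Hence
\[
d\psi_\nu=2\bigl(du_\nu\wedge\theta(v_\nu)+\theta(u_\nu)\wedge dv_\nu+du_\nu\wedge dv_\nu\bigr)=-2\,\theta(u_\nu)\wedge\theta(v_\nu).
\]

Suppose that $c\in\Q^k$ satisfies $\sum c_j\DV(x_j)=0$, and write $S(c)=\sum c_jS_j$. By (\ref{volume}), the identity
\[
\sum c_j\bigl(\Psi_j(u_j)-\Psi_{k+j}(u_{k+j})\bigr)=\sum c_j\bigl(u_jv_{k+j}-u_{k+j}v_j\bigr)
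\]
holds in $F_0$, and its right side belongs to $E$. So the form $\eta(c)=\sum c_j(\psi_j-\psi_{k+j})$ lies in $\Omega_E\cap\Omega_0$, and
\begin{equation}\label{deta}
d\eta(c)=-2\,\theta(S(c)).
\end{equation}
Choose such vectors $c^1,\dots,c^r$ with $S(c^1),\dots,S(c^r)$ linearly independent. We claim that the forms
\begin{equation}\label{forms}
\theta(y_1),\dots,\theta(y_\rho),\ \eta(c^1),\dots,\eta(c^r)
\end{equation}
are linearly independent over $F$.

Let $\iota_a$ denote contraction with $D_a$. The Lie derivative $\mathcal L_a=\iota_ad+d\iota_a$ satisfies $\mathcal L_a(h\omega)=(D_ah)\omega+h\mathcal L_a\omega$. It kills each $\theta(y)$, and by (\ref{deta}) it kills each $\eta(c)$. If some of the forms (\ref{forms}) are dependent over $F$, take a shortest relation between them, with one coefficient equal to 1. Applying the $\mathcal L_a$ shows that all its coefficients are in $\C$. So for any subset of (\ref{forms}), independence over $\C$ implies independence over $F$.

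Suppose first that $\sum\alpha_l\theta(y_l)=0$ with $\alpha_l\in\C$ not all zero. Express the $\alpha_l$ in terms of a basis $(a_s)$ of the additive group they generate. The relation becomes $\sum a_s\theta(y'_s)=0$, with $y_s'\in U$ not all zero. By Lemma \ref{axlemma}, each $e^{y'_s}$ is constant, so each $y_s'$ is constant. But $y_s'$ vanishes at the origin, so $y_s'=0$, a contradiction. Thus the $\theta(y_l)$ are independent over $F$, and $\theta$ is injective on $\C\otimes\bigwedge^2U$.

Now take a $\C$-linear relation between all the forms (\ref{forms}), and apply $d$. By (\ref{deta}) and the injectivity of $\theta$, the coefficients of the $\eta(c^s)$ are zero. The remaining coefficients are then zero as well. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ineq}]
The first inequality is Lemma \ref{easy}. For the second, let $\Omega'\subset\Omega_E$ be spanned by the differentials of $z$, of the $p_\nu,q_\nu$, and of the $e^{u_\nu},e^{v_\nu}$. Algebraic relations over $\Q$ between elements of $F_0$ hold in $F$ as well as in $\sC$. So Lemma \ref{runge} gives $\dim\Omega'\le1+\delta+\beta$.

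The quotient $\Omega_E/\Omega'$ is spanned by $dy_1,\dots,dy_\rho$. Differentiating $x_\nu\cdot w_\nu=z$ shows that $p_\nu\,du_\nu+q_\nu\,dv_\nu=0$ in this quotient. The matrix of these relations is the matrix of the $\ell_\nu$ in the basis $(y_l)$. It has entries in $F_0$ and rank $m$. Hence, by Lemma \ref{ax},
\[
\delta+\rho+r\le\dim\Omega_E\le(1+\delta+\beta)+(\rho-m). \qedhere
\]
\end{proof}

\section{Sporadic pairs of comparable lengths}\label{pairs}

We now deduce Theorem \ref{key} from Proposition \ref{ineq}. We keep the notation of section \ref{count} and return to working in $\sC$. We need the following result.

\begin{thm}[{\cite[Theorem 2]{BMZ}}]\label{bmz}
Let $Z\subset(\C^\times)^\rho$, $\rho\ge2$, be an irreducible curve defined over $\Qbar$ that is not contained in a translate of a proper subtorus. Then only finitely many points of $Z$ lie in algebraic subgroups of codimension at least $2$.
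\end{thm}

Observe that in a long tuple, $p_j$ and $q_j$ are linearly independent over $\Q$, since a fixed line contains at most two primitive vectors. The vector $(\re u_j,\re v_j)$ is non-zero and orthogonal to $x_j$. So $\re u_j$ and $\re v_j$ are also linearly independent over $\Q$.

\begin{lem}\label{single}
For each $j$, the elements $e^{u_j}$ and $e^{\bar u_j}$ are algebraically independent over $\Q$.
\end{lem}

\begin{proof}
We may take $k=j=1$. If the lemma fails, then $\beta=1$. Let $y_1,\dots,y_\rho$ be a basis of the additive group generated by $u_1,v_1,\bar u_1,\bar v_1$. Then $(e^{y_1},\dots,e^{y_\rho})$ is a generic point of an irreducible curve $Z$ over $\Qbar$, and almost all terms of this sequence lie on $Z$. These terms converge to the identity without being equal to it, so they give infinitely many points. For $0\ne y\in U$ the element $e^y$ is not constant, so $Z$ lies in no translate of a proper subtorus.

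The tensor $\ell_1-\ell_2=2(p_1\otimes\re u_1+q_1\otimes\re v_1)$ is non-zero. Multiplication $\sC\otimes U\to\sC$ sends it to $0$, and sends $\ell_1$ to $2\pi i$. So $\ell_1$ and $\ell_2$ are linearly independent. This means that for almost all $n$ the equations $e^{x_1\cdot w_1}=e^{x_1\cdot\bar w_1}=1$ are two independent multiplicative relations between the coordinates of the $n$th point. This contradicts Theorem \ref{bmz}.
\end{proof}

\begin{lem}\label{span}
Let $J\subset\{1,\dots,2k\}$, and suppose that the $e^{u_\nu}$ with $\nu\in J$ are algebraically independent over $\Q$.
\begin{enumerate}
\item[(a)] The elements $u_\nu,v_\nu$ with $\nu\in J$ are linearly independent over $\Q$.
\item[(b)] If $l\le k$ and both $u_l$ and $v_l$ lie in their $\Q$-span, then there is $\nu\in J$ such that the slopes $x_l$ and $x_\nu$ are related for almost all $n$. (Here $x_{k+j}$ is the slope $x_j$ on $C_j$.)
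\end{enumerate}
\end{lem}

\begin{proof}
For $\nu\in J$, choose a derivation $\partial_\nu$ of $L$ such that $\partial_\nu^\flat u_\nu=1$ and $\partial_\nu^\flat u_{\nu'}=0$ for the other $\nu'\in J$.

(a) Applying $\partial_\nu^\flat$ to a rational relation $\sum(a_\nu u_\nu+b_\nu v_\nu)=0$ gives $a_\nu+b_\nu g_\nu=0$, by (\ref{tangent}). So $a_\nu=b_\nu=0$.

(b) Write $w_l=\sum_{\nu\in J}\sigma_\nu w_\nu$ with rational $2\times2$ matrices $\sigma_\nu$. Applying $\partial_\nu^\flat$ gives
\[
\sigma_\nu\binom{1}{g_\nu}=(\partial_\nu^\flat u_l)\binom{1}{g_l}.
\]
Suppose that $\sigma_\nu\ne0$. Then the left side is non-zero, so $g_l$ is the ratio of its coordinates. Since $g_l$ is transcendental, $\sigma_\nu$ is invertible. Also $g_l\in\Q(g_\nu)$ is algebraic over $\Q(e^{u_\nu})$, and by algebraic independence this can happen for only one $\nu\in J$.

Hence $w_l=\sigma w_\nu$ for some $\nu\in J$ and $\sigma\in GL(2,\Q)$. The smooth curves $\Gamma_l$ and $\sigma\Gamma_\nu$ then meet in infinitely many points accumulating at $0$, so they are equal as germs. Finally, $(\sigma^Tx_l-x_\nu)\cdot w_\nu=0$ by the filling equations. The coordinates of a filling point are independent over $\R$, so $x_\nu=\sigma^Tx_l$.
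\end{proof}

Let $V_j$ be the $\Q$-span of $u_j+\bar u_j$ and $v_j+\bar v_j$, and let $W_j$ be the $\Q$-span of $u_j-\bar u_j$ and $v_j-\bar v_j$. By Lemmas \ref{single} and \ref{span}(a), the space $U_j=V_j\oplus W_j$ has the basis $u_j,v_j,\bar u_j,\bar v_j$. The \emph{support} of $S\in\bigwedge^2U$ is the smallest subspace $U'$ with $S\in\bigwedge^2U'$. Thus $S_j$ has support $U_j$.

\begin{lem}\label{pair}
Let $(x_1,x_2)$ be a long tuple whose terms are sporadic pairs. Then $e^{u_1},e^{\bar u_1},e^{u_2},e^{\bar u_2}$ are algebraically independent over $\Q$.
\end{lem}

\begin{proof}
We must show that $\beta=4$. Since the slopes are not related, Lemmas \ref{single} and \ref{span}(b) give $U_1\ne U_2$. So $S_1\ne S_2$, and $r\ge1$. Proposition \ref{ineq} now gives $m\le\beta$.

The tensors $\ell_j-\ell_{2+j}$ and $\ell_j+\ell_{2+j}$ are non-zero elements of $\sC\otimes V_j$ and $\sC\otimes W_j$ respectively. Also $U=(V_1+V_2)\oplus(W_1+W_2)$, as the first summand is real and the second is imaginary. So $m=m_V+m_W$, where $m_V\in\{1,2\}$ is the rank of the two differences and $m_W\in\{1,2\}$ is the rank of the two sums. We make two observations.

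\smallskip
(1) \emph{If $m_V=1$ then $V_1=V_2$, and if $m_W=1$ then $W_1=W_2$.}
If $m_V=1$, then $p_1\otimes(u_1+\bar u_1)+q_1\otimes(v_1+\bar v_1)$ lies in $\sC\otimes V_2$. As $p_1$ and $q_1$ are independent over $\Q$, this forces $V_1\subset V_2$. The other case is the same.

\smallskip
(2) \emph{If $V_1=V_2$ or $W_1=W_2$, then $\beta=2$.}
By Lemma \ref{single}, there are two derivations of $L$ whose maps $\partial^\flat$ send $(u_j,\bar u_j)$ to $(1,0)$ and $(0,1)$. They send $(u_j\pm\bar u_j,v_j\pm\bar v_j)$ to $(1,g_j)$ and $\pm(1,\bar g_j)$, which are independent. So $\exp(V_j)$ generates a field of transcendence degree 2, and every element of $\exp(U_j)$ is algebraic over it. The same holds for $\exp(W_j)$. This proves (2).

\smallskip
If $m_V=1$ or $m_W=1$, then $\beta=2$. Since $m\le\beta$, we then have $m_V=m_W=1$, so $U_1=U_2$, a contradiction. Therefore $m=4$, and $\beta=4$.
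\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose that no $T_0$ works. After passing to a subsequence and relabelling, we obtain a long tuple $(x_1,x_2,x_3,x_4)$ such that, for every $n$, the pairs $(x_1,x_2)$ and $(x_3,x_4)$ are sporadic and $x_3$ is related to neither $x_1$ nor $x_2$.

By Lemmas \ref{pair} and \ref{span}(a), the element $S_1-S_2$ has support $U_1\oplus U_2$, and $S_3-S_4$ has support $U_3\oplus U_4$. Proposition \ref{ineq} gives $r\le1$, so these two non-zero elements are proportional. Hence $U_3\subset U_1\oplus U_2$. By Lemmas \ref{pair} and \ref{span}(b), $x_3$ is related to $x_1$ or to $x_2$ for almost all $n$. This is a contradiction.
\end{proof}

\section{Closed fillings of the figure eight knot complement and its sister}\label{sec.fig8}

We use the SnapPea bases for $m004$ and $m003$, as in \cite{HM}. Our main theorem is the following.

\begin{thm}\label{fig8}
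There is a thin set $\mathcal E$ with the following property. If $m004(a,b)$ is a hyperbolic manifold of volume $v$ and $v_\omega-v\notin\mathcal E$, then
\begin{enumerate}
\item[(a)] $N(v)=1$ if $4\nmid a$;
\item[(b)] $N(v)=2$ if $4\mid a$, the second manifold being $m003(a/2-b,2b)$.
\end{enumerate}
Only $o(\log\log T)$ relatively prime pairs with $|a|,|b|\le T$ are excluded. Moreover, $N(v)\le3$ for all but finitely many $v<v_\omega$.
\end{thm}

We take three facts from \cite[\S3 and Examples 5.1, 5.2]{HM}. First, the maps $(a,b)\mapsto(\pm a,\pm b)$ on slopes are induced by symmetries of $m004$, and $(a,b)\mapsto\pm(a+b,-b)$ is induced by a symmetry of $m003$. Second, if $a+2\sqrt{-3}\,b=\sqrt Q\,e^{i\vartheta}$, so that $Q=a^2+12b^2$, then
\begin{equation}\label{m004}
\DV_{m004}(a,b)=\frac{2\sqrt3\,\pi^2}{Q}-\frac{4\pi^4\cos4\vartheta}{\sqrt3\,Q^2}+O(Q^{-3}).
\end{equation}
Third, as a consequence of \cite{HMW},
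\begin{equation}\label{hmw}
\DV_{m003}=\DV_{m004}\circ\varphi,\qquad\text{where }\varphi(a,b)=(2a+b,\,b/2).
\end{equation}

Represent a slope $x$ on $m004$ by the point $x$, and a slope $x$ on $m003$ by the point $\varphi(x)$. These points lie in $\Z\times\frac12\Z$, on which $Q$ takes integer values. By an \emph{orbit} we mean a set $\{(\pm a,\pm b)\}$ in $\Z\times\frac12\Z$. The functions $Q$ and $\DV_{m004}$ are constant on orbits.

\begin{lem}\label{orbits}
\begin{enumerate}
\item[(a)] The cusps of $m004$ and $m003$ satisfy the hypothesis of Theorem \ref{general}(b), and related slopes on them are represented in the same orbit.
\item[(b)] A sufficiently large orbit represents at most two manifolds. It represents two if and only if its points are primitive integer vectors $(a,b)$ with $4\mid a$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\sigma\in G(C,C')$, where each of $C,C'$ is one of the two cusps. Let $\gamma\in GL(2,\Q)$ be the map that $\sigma^T$ induces on representing points. Since $\det\varphi=1$, we have $\det\gamma=\det\sigma$. By (\ref{hmw}) and Lemma \ref{group}(b), $\gamma$ satisfies (\ref{scale}) with $\DV_{m004}$ on both sides. The constant $\kappa$ for $m004$ is real and non-zero by (\ref{m004}), so Lemma \ref{group}(c) gives $\mu^4=|\mu|^2$. As $\gamma$ is rational, $\mu\in\Q(\sqrt{-3})$. Hence $\mu=\pm1$, and $\gamma(a,b)=(\pm a,\pm b)$.

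(b) The symmetries listed above show that an orbit represents at most one filling of $m004$ and at most one filling of $m003$, up to homeomorphism. If $(a,b)$ is a primitive integer vector, then $\varphi^{-1}(a,b)=(a/2-b,2b)$ is a primitive integer vector exactly when $4\mid a$. In that case the two fillings are not homeomorphic. Indeed, the core of a long filling is its unique shortest geodesic, so by Mostow rigidity a homeomorphism would give $m004\cong m003$.
\end{proof}

The next lemma is needed only to obtain the bound 3 in place of 4.

\begin{lem}\label{sameQ}
Two distinct orbits with the same sufficiently large value of $Q$ have different values of $\DV_{m004}$.
\end{lem}

\begin{proof}
Put $\epsilon=\pi/\sqrt Q$. The filling equation for $m004$ is
\[
u+\frac{e^{-i\vartheta}\sin\vartheta}{2\sqrt3}\bigl(f(u)-\tau u\bigr)=2i\epsilon e^{-i\vartheta}.
\]
Apply the implicit function theorem to this equation and its conjugate. By (\ref{volume}), $\DV_{m004}$ extends to a holomorphic function of $(\epsilon,e^{i\vartheta})$ near $\{0\}\times S^1$. The coefficient of each power of $\epsilon$ is a Laurent polynomial in $e^{i\vartheta}$ over $\Qbar$. The function is unchanged by $\epsilon\mapsto-\epsilon$ and $\vartheta\mapsto\vartheta+\pi$, since $f$ is odd, and by $\vartheta\mapsto-\vartheta$, by the symmetry of $m004$. So it is a holomorphic function of $s=\pi^2/Q$ and $c=\cos2\vartheta=(a^2-12b^2)/Q$ near $\{0\}\times[-1,1]$. By (\ref{m004}) its expansion is
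\begin{equation}\label{sc}
\DV_{m004}=2\sqrt3\,s-\tfrac4{\sqrt3}(2c^2-1)s^2+P_3(c)s^3+\cdots,\qquad P_3\in\Qbar[c].
\end{equation}

Suppose that the lemma fails for a sequence of pairs $(a,b),(a',b')$ with non-negative coordinates and $Q\to\infty$. Then $c\ne c'$. Subtracting the two instances of (\ref{sc}) and dividing by $s^2(c-c')$ gives $c+c'=sP(c,c')+O(s^2)$, for a fixed polynomial $P$ over $\Qbar$. Since the values of $Q$ agree, we can define an integer
\[
h=a^2-12b'^2=a'^2-12b^2 .
\]
It is non-zero because $\sqrt{12}$ is irrational, and
\begin{equation}\label{pi}
2h=Q(c+c')=\pi^2P(c,c')+O(1/Q).
\end{equation}
So $h$ is bounded, and we may assume that it is constant.

The numbers $\alpha=a+2\sqrt3\,b'$ and $\alpha'=a'+2\sqrt3\,b$ are positive elements of $\Z[\sqrt3]$ of norm $h$. There are finitely many such elements up to multiplication by powers of $2+\sqrt3$. So along a subsequence $\alpha/\alpha'$ is constant, or tends to $0$ or $\infty$. The Galois conjugates of $\alpha$ and $\alpha'$ are bounded, so $\alpha=2a+O(1)$ and $\alpha'=4\sqrt3\,b+O(1)$. Therefore
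\[
c=\frac{\alpha^2-\alpha'^2}{\alpha^2+\alpha'^2}+o(1)
\]
tends to an algebraic number $c_0$, and $c'\to-c_0$. Now (\ref{pi}) gives $0\ne2h=\pi^2P(c_0,-c_0)$, which contradicts the transcendence of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fig8}]
By \cite{CM} and the J{\o}rgensen--Thurston theory, all but finitely many hyperbolic 3-manifolds of volume less than $v_\omega$ are long fillings of $m004$ or $m003$; compare \cite[\S3]{HM}. So after discarding finitely many volumes $v<v_\omega$, we may compute $N(v)$ by counting the manifolds represented by large orbits.

Let $\mathcal E$ be the thin set given by Theorem \ref{general}(b) for these two cusps, enlarged by the numbers $v_\omega-v$ for the discarded volumes. If $v_\omega-v\notin\mathcal E$, then all slopes giving volume $v$ are related. By Lemma \ref{orbits}(a) they are represented in one orbit, and Lemma \ref{orbits}(b) gives (a) and (b). The count of excluded pairs is part of Theorem \ref{general}(b).

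For the last assertion, let $v$ be close to $v_\omega$. By Theorem \ref{general}(a), the manifolds of volume $v$ are represented by at most two orbits. If $N(v)>3$, then there are two orbits and each represents two manifolds. On each of them $4\mid a$ and $b$ is odd, so the corresponding values $Q,Q'$ are both congruent to $12$ modulo $16$. But (\ref{m004}) gives
\[
\frac{2\sqrt3\,\pi^2}{\DV_{m004}}=Q+\frac{2\pi^2}{3}\cos4\vartheta+O(1/Q),
\]
so $|Q-Q'|\le4\pi^2/3+o(1)<14$. Hence $Q=Q'$, contrary to Lemma \ref{sameQ}.
\end{proof}

\begin{rmk}
The same proof shows that, outside the same set of volumes, $m003(a,b)$ is determined by its volume if and only if $b\not\equiv2\bmod4$.
\end{rmk}

\begin{rmk}
Theorem \ref{fig8} applies to very sparse families of slopes. For example, all but $o(\log\log T)$ of the homology spheres $m004(1,n)$ with $2\le n\le T$ are determined by their volumes. For all large $n$, at least one of $m004(1,2^{2^n})$ and $m004(1,2^{2^{n+1}})$ is determined by its volume.
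\end{rmk}

\section{Cusped fillings of the $(-2,3,8)$-pretzel link complement}\label{sec.pretzel}

Agol \cite{Ag} proved that the 2-cusped manifolds of least volume $v_{\omega^2}=3.663862\ldots$ are $m125$ and the Whitehead link complement $m129$. Each has a symmetry exchanging its cusps, so we fill only the first cusp.

\begin{thm}\label{pretzel}
There is a thin set $\mathcal E'$ with the following property. If $m125(a,b)$ is a hyperbolic manifold of volume $v$ and $v_{\omega^2}-v\notin\mathcal E'$, then $N_C(v)=1$. Only $o(\log\log T)$ relatively prime pairs with $|a|,|b|\le T$ are excluded.
\end{thm}

\begin{proof}
The expansions in \cite[Examples 5.3, 5.4]{HM}, which are based on \cite{AD} and \cite{NR}, take the form (\ref{asymp}) with
\[
\zeta=a+bi,\quad\kappa=\frac{1-3i}{24}\quad\text{for }m125,\qquad
\zeta=\frac{a+2bi}{\sqrt2},\quad\kappa=\frac1{12}\quad\text{for }m129 .
\]
The ratio of the two values of $|\kappa|$ is $\sqrt{10}/2$, which is irrational. So by Lemma \ref{group}, the set $G(C,C')$ for these two cusps is empty. In particular, they satisfy the hypothesis of Theorem \ref{general}(b).

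Now apply Lemma \ref{group}(c) to $\sigma^T$, where $\sigma\in G(C,C)$ and $C$ is the cusp of $m125$. Here $\mu\in\Q(i)$ and $|\mu|=1$. The second alternative would give $\mu^4=(1-3i)/(1+3i)$. This is impossible, since the right side has valuation $-1$ at the prime $2+i$. So $\sigma^T$ acts on $a+bi$ as multiplication by a power of $i$. These maps on slopes are induced by symmetries of $m125$ \cite[\S4]{HM}. Thus all slopes on the two cusps that are related to a given slope on $m125$ give homeomorphic fillings.

By \cite{Ag} and the J{\o}rgensen--Thurston theory, every cusped manifold whose volume is less than $v_{\omega^2}$ and close enough to it is a long filling on one cusp of $m125$ or $m129$; compare \cite[\S4]{HM}. The theorem now follows from Theorem \ref{general}(b), after adding finitely many numbers to the thin set given there.
\end{proof}

\section{Some remaining questions}\label{open}

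\begin{enumerate}
\item Does a finite set of cusps carry only finitely many sporadic pairs?

\smallskip\noindent
This would make $\mathcal E$ and $\mathcal E'$ finite, and would answer Question 4 of \cite[\S9]{HM} up to finitely many cases. A sequence of sporadic pairs has $r\ge1$ and $\beta\le m$, so it would be enough to remove the term $+1$ from Proposition \ref{ineq}. That term is the price of treating $2\pi i$ as a variable, which we do because Lemma \ref{runge} needs coefficients in a number field.

\medskip
\item Is the upper limit of $N(v)$, as $v$ increases to $v_\omega$, equal to 2 or to 3?

\smallskip\noindent
By Theorem \ref{fig8} these are the only possibilities. A positive answer to (1) would give 2.

\medskip
\item Can the constant $T_0$ in Theorem \ref{key} be bounded explicitly in terms of $\mathcal C$ and $\lambda$?

\medskip
\item Is there a version of Theorem \ref{key} for fillings on several cusps at once?
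\end{enumerate}

\end{document}
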